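\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\gv}{\mathsf g}
\newcommand{\D}{\mathsf D}
\newcommand{\M}{\mathsf M}
\newcommand{\ads}{g_{\mathrm{AdS}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Boundary observability in sharp time for the Einstein equations
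on asymptotically anti-de Sitter spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a boundary observability inequality for the nonlinear Einstein
vacuum equations with negative cosmological constant, in every dimension
$n+1\geq4$. For solutions close to anti-de Sitter space, the boundary
metric and the holographic stress tensor on $[-T,T]$ determine the whole
bulk metric, with Lipschitz stability, if $T>\pi/2$. They do not
determine it if $T<\pi/2$. The same inequality holds near every solution
that satisfies a null convexity condition. No symmetry, stationarity or
analyticity is assumed. This makes the bulk-boundary correspondence of
Holzegel and Shao, which gives uniqueness near the conformal boundary,
both global and quantitative.

The curvature obeys a system of wave equations with inverse-square
boundary potentials. We estimate it by a global Carleman inequality
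whose weight is singular at the conformal boundary and vanishes at both
ends of the time interval, so that no energy estimate is needed. The
diffeomorphism freedom is removed by transport along two families of
curves with different focal lines.

The method also gives uniqueness among all geodesically complete vacuum
spacetimes, of any size and topology, and extends symmetries of the
boundary data to the whole bulk.
\end{abstract}
\tableofcontents

\section{Introduction}

The wave equation with a potential $\kappa(1-\kappa)/d^2$, where $d$ is
the distance to the boundary, is the scalar model for fields on
asymptotically anti-de Sitter spacetimes. Enciso, Shao and Vergara
\cite{ESV} proved that it is observable from the boundary of a ball,
and Wei \cite{Wei} found the sharp time. The purpose of this paper is to
prove sharp-time observability for the Einstein equations themselves.

Let $n\geq3$, let $\B\subset\mathbb R^n$ be the open unit ball, and put
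\[
 r=|x|,\qquad M_T=[-T,T]\times\B,\qquad
 \Gamma_T=[-T,T]\times\Sph^{n-1},\qquad
 \overline M_T=M_T\cup\Gamma_T .
\]
Fix $r_0\in(0,1)$ and call $\{r\geq r_0\}$ the \emph{collar}. Fix a
smooth radial function $\rho$, positive in $\B$ and equal to
$2(1-r)/(1+r)$ on the collar. We study Lorentzian metrics satisfying
\begin{equation}\label{eq:einstein}
 \begin{cases}
  \Ric(g)=-ng&\text{in }M_T,\\
  g=\rho^{-2}\bigl(d\rho^2+\gv(\rho)\bigr)&\text{on the collar},
 \end{cases}
\end{equation}
where $\gv(\rho)$ is a family of metrics on $\Gamma_T$. The second line
is the Fefferman--Graham gauge, which can be arranged near the boundary
by a diffeomorphism \cite{Graham}. The basic solution is anti-de Sitter
space,
\[
 \ads=-\Bigl(\frac{1+r^2}{1-r^2}\Bigr)^2dt^2+\frac{4|dx|^2}{(1-r^2)^2}.
\]

Logarithms occur at the boundary when $n$ is even. Set
$z=\rho^n\log\rho$ for even $n$ and $z=0$ for odd $n$. A function $f$ on
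$\overline M_T$ is \emph{regular} if $f=F(t,x,z)$ with $F$ smooth. We
let $\|f\|_k$ be the infimum of $\|F\|_{C^k}$ over all representations
with $F\in C^k$, the last variable ranging over a fixed compact
interval. For odd $n$ this is the usual $C^k$ norm, and for every $n$
the norm $\|\cdot\|_3$ dominates the $C^3$ norm. A metric
$g=\rho^{-2}\bar g$ is \emph{admissible} if $\bar g$ is regular and
Lorentzian on $\overline M_T$, $dt$ is timelike, and the second line of
\eqref{eq:einstein} holds. It is a \emph{vacuum metric} if the first line
holds as well. In that case
\[
 \gv(\rho)=\gv^{(0)}+\rho^2\gv^{(2)}+\dots+z\,\gv^{(\star)}
 +\rho^n\gv^{(n)}+\cdots;
\]
see \cite{FG,Shao}. The boundary metric $\gv^{(0)}$ and the coefficient
$\gv^{(n)}$, which encodes the boundary stress tensor, are the
\emph{holographic data} of $g$. They correspond to the weighted Dirichlet
and Neumann traces of the scalar model with $\kappa=(1-n)/2$. For two
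vacuum metrics we write
\[
 \delta_k(g,g')=\|\gv^{(0)}-\gv'^{(0)}\|_{C^k(\Gamma_T)}
 +\|\gv^{(n)}-\gv'^{(n)}\|_{C^k(\Gamma_T)} .
\]
The closest earlier result is the following.

\begin{theorem}[Holzegel--Shao {\cite[Theorem~1.5]{HS}}]\label{thm:HS}
Let two vacuum metrics have the same holographic data on a relatively
compact open subset $\mathcal D$ of the boundary. Assume that there is a
$C^4$ function $\eta$, positive on $\mathcal D$ and zero on
$\partial\mathcal D$, such that
$\eta^{-1}\Hess_{\gv^{(0)}}\eta-\gv^{(2)}$ is uniformly positive in null
directions. Then the two metrics are isometric near $\mathcal D$.
\end{theorem}

The hypothesis is the generalized null convexity criterion of
Chatzikaleas and Shao \cite{CS}. The conclusion concerns a neighbourhood
of the boundary, and it carries no estimate. To observe the whole
spacetime we ask the convexity to persist in the interior.

\begin{definition}\label{def:convex}
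Let $0<T_0<T$. A vacuum metric $g$ on $M_T$ is \emph{null convex on
$(-T_0,T_0)$} if there are
\begin{itemize}
\item a function $\eta(t)=(T_0^2-t^2)^3\eta_0(t)$, with $\eta_0$ smooth
and positive on $[-T_0,T_0]$,
\item a smooth radial function $y$ on $\overline\B$, with
$\partial_ry<0$ for $r>0$ and $y=\rho+O(\rho^3)$ at $r=1$,
\end{itemize}
such that the form
\begin{equation}\label{eq:B}
 B=\eta^{-1}\Hess_{\bar g}\eta-y^{-1}\Hess_{\bar g}y
\end{equation}
satisfies $B(L,L)>0$ at all points of $(-T_0,T_0)\times\overline\B$, for
every null vector $L\neq0$ with $L(y/\eta)=0$.
\end{definition}

The form $B$ is continuous up to the boundary, because
$\Hess_{\bar g}\rho=\frac12\partial_\rho\gv$ vanishes there. On the
boundary, the condition is the positivity required in
Theorem~\ref{thm:HS}. In the interior it says that the level sets of
$\eta/y$ are strictly pseudoconvex. Our main result is the following
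observability inequality.

\begin{theorem}[Observability]\label{thm:main}
Let $0<T_1<T_0<T$, and let $g_*$ be a vacuum metric on $M_T$ that is
null convex on $(-T_0,T_0)$. There is $\epsilon>0$ with the following
property. Let $\mathscr B$ be any set of vacuum metrics on $M_T$ with
\[
 \sup_{g\in\mathscr B}\|\bar g-\bar g_*\|_3\leq\epsilon,\qquad
 \sup_{g\in\mathscr B}\|\bar g\|_j<\infty\quad\text{for every }j .
\]
For every $l$ there are $k$ and $C$ such that, for all
$g,g'\in\mathscr B$, some smooth embedding
$\Psi:\overline M_{T_1}\to\overline M_T$, equal to the identity on the
collar, satisfies
\begin{equation}\label{eq:obs}
 \bigl\|\rho^2(\Psi^*g'-g)\bigr\|_{l}\leq C\,\delta_k(g,g')
 \qquad\text{on }\overline M_{T_1}.
\end{equation}
In particular, if the holographic data agree, then $\Psi$ is an isometry.
\end{theorem}

Near anti-de Sitter space the required time can be found exactly.

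\begin{theorem}[Sharp time]\label{thm:sharp}
\textup{(i)} If $\pi/2<T_0<T$, then $\ads$ is null convex on
$(-T_0,T_0)$, and so is every vacuum metric $g$ for which
$\|\rho^2(g-\ads)\|_3$ is small enough. Hence the conclusion of
Theorem~\ref{thm:main} holds with $g_*=\ads$ for all $T>\pi/2$ and
$0<T_1<T$.

\textup{(ii)} Let $0<T_1<T<\pi/2$ and $k\in\mathbb N$. There are vacuum
metrics $g,g'$ on $M_T$, with $\|\rho^2(g-\ads)\|_k$ and
$\|\rho^2(g'-\ads)\|_k$ arbitrarily small, that coincide near $\Gamma_T$
but admit no isometric embedding $(M_{T_1},g)\to(M_T,g')$ equal to the
identity near the boundary.
\end{theorem}

For uniqueness alone, closeness of the second spacetime can be replaced
by completeness.

\begin{theorem}[Rigidity and symmetries]\label{thm:rigid}
Let $g$ be a vacuum metric on $M_T$ that is null convex on $(-T_0,T_0)$.

\textup{(i)} Let $(M',g')$ be any smooth, spacelike geodesically complete
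Lorentzian manifold of dimension $n+1$ with $\Ric(g')=-ng'$. Suppose that
$M'$ contains a copy of the collar on which $\rho^2g'$ is regular, has
the form $d\rho^2+\gv'(\rho)$, and has the holographic data of $g$. Then
the identification of the collars extends to a local isometry from
$((-T_0,T_0)\times\B,g)$ to $(M',g')$.

\textup{(ii)} Every smooth vector field $X$ on $\Gamma_T$ with
$\mathcal L_X\gv^{(0)}=\mathcal L_X\gv^{(n)}=0$ extends to a Killing
field of $g$ on $(-T_0,T_0)\times\B$.
\end{theorem}

\begin{remark}
The two metrics in \eqref{eq:obs} need not satisfy a common boundary
condition, and their boundary metrics may depend on time. By
Theorems~\ref{thm:sharp} and~\ref{thm:rigid}(ii), a solution near $\ads$
whose data are stationary for a time longer than $\pi$ is stationary
throughout the bulk.
\end{remark}

\begin{remark}
Definition~\ref{def:convex} contains no smallness assumption, but we
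verify it only for perturbations of $\ads$. The estimate
\eqref{eq:obs} loses finitely many derivatives, and we do not optimize
their number. The case $T=\pi/2$ is not decided here.
\end{remark}

\begin{remark}
Observability is usually derived from a Carleman estimate combined with
an energy estimate. The latter is delicate for the singular Einstein
system, and we avoid it. Our weight behaves like a large fixed power of
$\eta(t)/\rho$. Because $\eta$ vanishes to third order, the weight stays
pseudoconvex at the corners $\rho=0$, $|t|=T_0$, and cutting off in time
produces no error. A second difficulty is that a gauge transported
inwards from the boundary must focus somewhere. We use two such gauges,
each with its own weight, and estimate the transition between them.
\end{remark}

\subsection{Related results}

For the scalar model, \cite{ESV} treats the ball and $-\frac12<\kappa<0$,
and Jena and Shao \cite{JS} treat domains with a convex foliation. Both
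papers need a large observation time. Wei \cite{Wei} reaches the sharp
time for all $\kappa<0$ on the ball, by separation of variables and
Ingham--Beurling inequalities. Such spectral methods are not available
here, since the coefficients depend on the unknown solution.

Solutions of \eqref{eq:einstein} are constructed from initial and boundary
data in \cite{Friedrich,EK}. Unique continuation from conformal infinity
is due to Biquard \cite{Biquard} for Riemannian Einstein metrics, and to
Chru\'sciel and Delay \cite{CD11} for stationary spacetimes. Anderson
\cite{Anderson} obtained a global extension of stationarity, conditional
on a unique continuation property. The time-dependent theory near the
boundary was developed in \cite{HS16,MS,CS} for linear waves and in
\cite{McGill,HS} for the Einstein equations. The version of
Theorem~\ref{thm:rigid}(ii) near the boundary is in \cite{HS}.

Several ingredients below have earlier sources. Comparing two Einstein
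metrics through a wave equation for the curvature and transport equations
for frames is the method of Alexakis \cite{Alexakis}; see also Ionescu
and Klainerman \cite{IK}. It makes qualitative continuation along a
pseudoconvex foliation a natural expectation. To our knowledge, no
estimate of the bulk metric by its holographic data was known in the
dynamical setting. The level sets of $\rho/\eta$ and the time span $\pi$
appear in \cite{HS16,CS}. The cancellation in Lemma~\ref{lem:bianchi} has
a counterpart in the vertical wave equations of \cite{HS}. Pairs of
weights with distinct critical points are used in \cite{ESVheat,JS},
weights that vanish at the ends of the time interval in \cite{FI}, and
the convexification of weights is H\"ormander's \cite{Hormander}.

\paragraph{Organization of the paper.}
Section~\ref{sec:system} derives the equations for the difference of two
spacetimes. Section~\ref{sec:reduction} states the Carleman estimate and
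deduces observability from it. Section~\ref{sec:carleman} proves that
estimate. Appendix~\ref{app:A} treats the boundary expansion and the
failure for $T<\pi/2$. Appendix~\ref{app:B} proves
Theorem~\ref{thm:rigid}.

\paragraph{Notation.}
The symbol $\partial$ stands for the Cartesian derivatives in $(t,x)$,
and $|\cdot|$ for the Euclidean norm of an array of components. We put
\[
 \D=\rho\,\partial,\qquad |w|_j=\sum_{i\leq j}|\D^iw|,\qquad
 [w]=|w|+|Nw|+\rho^2|\partial w| .
\]
Here $N$ is the $g$-gradient of $\log\rho$, so $N=\rho\partial_\rho$ on
the collar. The scalar wave operator
\begin{equation}\label{eq:box}
 \Box_g=\rho^2\Box_{\bar g}-(n-1)N
\end{equation}
and all vector fields act componentwise on arrays. Latin tensor indices
refer to orthonormal frames.

\section{Exact wave--transport reduction}\label{sec:system}

In this section we show that the difference of two curvature tensors
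satisfies a wave equation whose only singular terms have the form
$\rho^{-2}u$ and $\rho^{-1}\partial_\rho u$. It is coupled to a transport
equation for the difference of the frames and connections.

\paragraph{Curvature identities.}
For any Lorentzian metric let $\E=\Ric+ng$ and $W=R-R_0$, where $R$ is
the curvature tensor and $R_0$ is the curvature tensor of constant
sectional curvature $-1$. If $\E=0$, then $W$ is the Weyl tensor. Put
$W_j=\nabla^jW$ and $(W_{j+1})_a=\nabla_aW_j$, and write
$\tr W_{j+2}=\nabla^a\nabla_aW_j$. An endomorphism $L$ acts on covariant
tensors by
\[
 (L\cdot S)(X_1,X_2,\dots)=-\sum_iS(X_1,\dots,LX_i,\dots),
\]
and we set $J(X,X')X''=g(X,X'')X'-g(X',X'')X$.

\begin{lemma}\label{lem:bianchi}
In every orthonormal frame, and for every vector $X$,
\begin{align}
 \tr W_{j+2}&=\mathcal R_j,\label{eq:I1}\\
 g^{ab}J(e_a,X)\cdot(W_{j+1})_b
 &=-(j+2)X^b(W_{j+1})_b+X^b\mathcal R_{j,b}.\label{eq:I2}
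\end{align}
Each $\mathcal R$ is the sum of a universal polynomial in the components
of $W_0,\dots,W_j$ and a universal linear expression in those of
$\nabla^{j+1}\E$ and $\nabla^{j+2}\E$.
\end{lemma}

\begin{proof}
The tensor $R_0$ is parallel and has constant frame components. By the
second Bianchi identity, the divergence of $W$ is linear in $\nabla\E$,
and $\nabla^a\nabla_aW$ is quadratic in $R$ plus linear in $\nabla^2\E$.
Interchanging two derivatives in $W_{j+1}$ or $W_{j+2}$ costs a
polynomial in $W_0,\dots,W_j$. This proves \eqref{eq:I1}.

On the vectors $X_1,\dots,X_{j+4}$, the left side of \eqref{eq:I2} equals
\[
 -\sum_i(\nabla_{X_i}W_j)(\dots,X,\dots)
 +\sum_ig(X,X_i)(\nabla^aW_j)(\dots,e_a,\dots),
\]
where the displayed entry replaces $X_i$. Every divergence in the second
sum is of type $\mathcal R$: for a curvature slot use the divergence of
$W$, and for a derivative slot use \eqref{eq:I1} with $j-1$. In the first
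sum we work modulo commutators. Each of the $j$ derivative slots
contributes $\nabla_XW_j$. Each of the two antisymmetric pairs of
curvature slots also contributes $\nabla_XW_j$, by the second Bianchi
identity.
\end{proof}

\paragraph{Two radial patches.}
Let $\chi_0\in C_c^\infty(\{r<r_0\})$ equal one near the origin, and let
$\mathbf e\in\mathbb R^n$ be a unit vector. For a small $b>0$, to be fixed
in Proposition~\ref{prop:carleman}, define diffeomorphisms of
$\overline\B$ and radius functions by
\[
 \iota_\pm(x)=x\mp4b\chi_0(x)\mathbf e,\qquad r_\pm=|\iota_\pm(x)| .
\]
The sets $\{r_\pm\leq2b\}$ are disjoint round balls outside the collar.
Put
\[
 \Q_\pm=[-T_0,T_0]\times\{b\leq r_\pm<1\},\qquad
 \mathcal A_\pm=[-T_0,T_0]\times\{b\leq r_\pm\leq2b\}.
\]
Let $Y_\pm$ be the pull-back by $\iota_\pm$ of the inward field
$-\frac14(1+r)^2\partial_r$, and let $Z_\pm=\rho Y_\pm$. On the collar,
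$Y_\pm=\partial_\rho$. We omit the sign when only one patch is involved.

\paragraph{Frames and developments.}
Let $g$ be a vacuum metric on $M_T$. The Gram--Schmidt process applied to
$\partial_1,\dots,\partial_n,\partial_t$ gives a $\bar g$-orthonormal
frame $\bar e_a$. Let $e_a=\rho\bar e_a$, with dual coframe $\theta$ and
connection form $\omega$. The formula for the connection of a conformal
metric gives
\begin{equation}\label{eq:omega}
 \nabla_{e_a}e_c=J(e_a,N)e_c+\rho^2\bar\nabla_{\bar e_a}\bar e_c,
 \qquad\text{so}\qquad \omega(e_a)=J(e_a,N)+O(\rho).
\end{equation}

Let $(M',\tilde g)$ be a second Lorentzian manifold, not necessarily
Einstein, that contains the collar. We assume that $\rho^2\tilde g$ is
regular there, has the form $d\rho^2+\tilde\gv(\rho)$, and satisfies
\begin{equation}\label{eq:contact}
 \tilde\gv-\gv=O(\rho^p)\qquad\text{for some integer }p\geq1 .
\end{equation}
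On the collar let $S=\frac12\gv^{-1}\partial_\rho\gv$, extended by
$S\partial_\rho=0$. Define $\tilde S$ in the same way, and solve
\begin{equation}\label{eq:P}
 \partial_\rho\mathcal P=\mathcal PS-\tilde S\mathcal P,\qquad
 \mathcal P|_{\rho=0}=I .
\end{equation}
Since $\nabla_{\partial_\rho}=\mathcal L_{\partial_\rho}+S-\rho^{-1}$ on
vector fields, $\mathcal P$ intertwines the radial parallel transports of
$g$ and $\tilde g$. It is therefore an isometry from $g$ to $\tilde g$ on
each tangent space. It fixes $\partial_\rho$.

A \emph{framed map} is a smooth map $s=(\Psi,f)$ from $\Q$ to the
orthonormal frame bundle of $(M',\tilde g)$ that equals
$(\id,\mathcal Pe)$ on the collar. Here $\Psi$ is the base point and
$f=(f_a)$ is the frame. Define one-forms on $\Q$ by
\begin{equation}\label{eq:forms}
 d\Psi=\tilde\theta^af_a,\qquad
 \tilde\nabla f_c=\tilde\omega^a{}_cf_a,\qquad
 \alpha=(\tilde\theta-\theta,\ \tilde\omega-\omega).
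\end{equation}
Where $\alpha=0$, the map $\Psi$ is a local isometry and
$f_a=d\Psi(e_a)$. We call $s$ a \emph{development} if $\alpha(Y)=0$, that
is,
\begin{equation}\label{eq:ode}
 Y\Psi=\theta^a(Y)f_a,\qquad
 \tilde\nabla_Yf_c=\omega^a{}_c(Y)f_a .
\end{equation}
This is Cartan's rolling of one manifold on the other along the integral
curves of $Y$. The map $(\id,\mathcal Pe)$ solves \eqref{eq:ode} on the
collar.

For a covariant tensor $\tilde S$ on $M'$, let $\tilde S^\sharp$ be the
array of its components at $\Psi$ in the frame $f$. We regard this array
as a tensor on $\Q$ by means of the frame $e$. Fix $m\geq1$. Our unknowns
are
\[
 u_j=\tilde W_j^\sharp-W_j,\qquad u=(u_0,\dots,u_m),\qquad
 v=\rho^2\alpha,
\]
where $\alpha$ is taken in its Cartesian components. The \emph{defect}
\[
 \mathfrak e=\sum_{j\leq m+2}
 \bigl|(\tilde\nabla^j\tilde\E)^\sharp\bigr|+|\alpha(Z)|_{m+1}
\]
vanishes if $\tilde g$ is Einstein and $s$ is a development. The bound
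\eqref{eq:contact} survives tangential differentiation and
$\rho\partial_\rho$, by regularity. Gronwall's inequality in
\eqref{eq:P} then shows that $|\mathcal P-I|_i=O(\rho^p)$. Hence
\begin{equation}\label{eq:vanish}
 |u|_i+|v|_i=O(\rho^p)\qquad\text{for every }i .
\end{equation}

From now on $\M$ denotes a matrix-valued function, not always the same,
with $|\M|_{m+1}\leq C$. The constants depend only on $m$, the patches,
and the following \emph{structural bounds}, in which $m'\geq m$ is a
number depending only on $m$:
\begin{itemize}
\item bounds in $\|\cdot\|_{m'}$ for $\bar g$ and its inverse, and for
$\rho^2\tilde g$ and its inverse on the collar;
\item $C^{m'}$ bounds for $s$ on $\Q\cap\{r\leq r_0\}$, and for
$\tilde g$ and its inverse on a compact neighbourhood of the image of
this set.
\end{itemize}
They do not depend on $p$. In this notation
$\theta,\omega,\tilde\theta,\tilde\omega=\rho^{-1}\M$. Moreover,
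\begin{equation}\label{eq:Wsmall}
 W_j=\rho\M,\qquad \tilde W_j^\sharp=\rho\M\qquad(j\leq m+2).
\end{equation}
Indeed, $d\rho$ has $\bar g$-length one on the collar. By the conformal
change formula, the frame components of $W$ there are combinations of
$\rho\Hess_{\bar g}\rho$ and $\rho^2R(\bar g)$. The same holds for
$\tilde g$.

\begin{lemma}[The difference system]\label{lem:system}
Every framed map satisfies
\begin{align}
 \nabla u_j&=u_{j+1}+\M v\qquad(j\leq m+1),\label{eq:prolong}\\
 Zv&=\M v+\rho\M u_0+\rho\,\D(\alpha(Z)),\label{eq:transport}\\
 |\Box_gu|&\leq C\bigl([u]+|v|_1+\mathfrak e\bigr).\label{eq:wave}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:forms},
$d\tilde W_j^\sharp+\tilde\omega\cdot\tilde W_j^\sharp
=(\tilde W_{j+1}^\sharp)_a\tilde\theta^a$. Replace
$(\tilde\theta,\tilde\omega)$ by $(\theta,\omega)+\alpha$ and evaluate on
$e_a$. Since $\alpha(e_a)=\rho^{-1}\M v$, the bound \eqref{eq:Wsmall}
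gives $\nabla\tilde W_j^\sharp=\tilde W_{j+1}^\sharp+\M v$. This is
\eqref{eq:prolong}.

The structure equations
\[
 d\theta^a=-\omega^a{}_c\wedge\theta^c,\qquad
 d\omega^a{}_b=-\omega^a{}_c\wedge\omega^c{}_b
 +\tfrac12R^a{}_{bcd}\,\theta^c\wedge\theta^d
\]
also hold for $(\tilde\theta,\tilde\omega,\tilde R^\sharp)$, as these are
pull-backs from the frame bundle. Subtraction gives
$d\alpha=\rho^{-1}\M\alpha+\rho^{-2}\M u_0$. Cartan's formula
$\mathcal L_Z\alpha=d\alpha(Z,\cdot)+d(\alpha(Z))$ now yields
\eqref{eq:transport}.

Let $j\leq m$. Apply \eqref{eq:prolong} twice, and subtract the
identities \eqref{eq:I1} for the two metrics. We obtain
\begin{equation}\label{eq:tensorwave}
 |\nabla^a\nabla_au_j|\leq C(|u|+|v|_1+\mathfrak e).
\end{equation}
The tensorial and componentwise wave operators are related by
\[
 \nabla^a\nabla_au_j=\Box_gu_j+2g^{ab}\omega(e_a)\cdot e_bu_j+O(|u_j|).
\]
By \eqref{eq:omega} and \eqref{eq:prolong},
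\[
 g^{ab}\omega(e_a)\cdot e_bu_j
 =g^{ab}J(e_a,N)\cdot(u_{j+1})_b+O(|u|+\rho^2|\partial u|+|v|).
\]
Subtract the identities \eqref{eq:I2} for the two metrics, using the
frame components $X^b=N^b$ in both. This gives
\[
 g^{ab}J(e_a,N)\cdot(u_{j+1})_b
 =-(j+2)N^b(u_{j+1})_b+O(|u|+\mathfrak e).
\]
Finally, $N^b(u_{j+1})_b=Nu_j+O(|u|+|v|)$ by \eqref{eq:prolong}. Together
with \eqref{eq:tensorwave}, these relations prove \eqref{eq:wave}.
\end{proof}

\paragraph{The transition between the patches.}
Let $s_\pm$ be framed maps on $\Q_\pm$. We regard the frame bundle as a
submanifold of a Euclidean space. If $M'=M_T$ we use the Cartesian
components of $(\Psi,f)$, and otherwise we use any proper embedding. Then
\eqref{eq:forms} reads $ds=\mathcal K(s)(\tilde\theta,\tilde\omega)$,
and $\tilde W^\sharp_j$ is a function of $s$. Both $\mathcal K$ and this
function extend smoothly to the ambient space. For $M'=M_T$ they are
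explicit polynomials in $f$, with coefficients smooth in $\Psi\in M_T$.
The difference $\xi=s_+-s_-$ vanishes on the collar. On the rest of
$\Q_+\cap\Q_-$ the mean value theorem gives
\begin{equation}\label{eq:xi}
 \partial\xi=\M\xi+\M v_++\M v_-,\qquad u_+-u_-=\M\xi .
\end{equation}

\section{Reduction to a global Carleman estimate}\label{sec:reduction}

Let $g_*$ be null convex on $(-T_0,T_0)$, with functions $\eta$ and $y$.
Given a smooth $G:\mathbb R\to\mathbb R$ with $1\leq G'\leq G_\infty$,
and $\lambda\geq1$, put
\[
 y_\pm=y\circ\iota_\pm,\qquad \psi_\pm=\log\frac{\eta}{y_\pm},\qquad
 \varphi_\pm=G(\psi_\pm),\qquad
 \dd\mu_\pm=e^{2\lambda\varphi_\pm}\rho^{-4}\dd t\dd x .
\]
The bounds on $G'$ give, for each $T_1<T_0$,
\begin{equation}\label{eq:size}
 e^{\lambda\varphi_\pm}\leq C_\lambda\,\eta^\lambda
 \rho^{-G_\infty\lambda},\qquad
 e^{\lambda\varphi_\pm}\geq c_{\lambda,T_1}\,\rho^{-\lambda}
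 \quad\text{for }|t|\leq T_1 .
\end{equation}
The next estimate is proved in Section~\ref{sec:carleman}.

\begin{proposition}[Global Carleman estimate]\label{prop:carleman}
One can choose $b$, $G$ and constants $\epsilon_0,\lambda_0,C>0$ such
that the following holds for every vacuum metric $g$ with
$\|\bar g-\bar g_*\|_3\leq\epsilon_0$ and every $\lambda\geq\lambda_0$.
If $w\in C^\infty(\Q_\pm)$ vanishes near $r_\pm=b$ and
$|w|_2=O(\rho^{G_\infty\lambda+2})$, then
\begin{equation}\label{eq:carleman}
 \lambda\int_{\Q_\pm}[w]^2\dd\mu_\pm
 \leq C\int_{\Q_\pm}|\Box_gw|^2\dd\mu_\pm .
\end{equation}
\end{proposition}

No condition is imposed on $w$ at $t=\pm T_0$. We fix this choice of $b$
and $G$, and add two elementary estimates.

\begin{lemma}[Transport estimate]\label{lem:transport}
For large $\lambda$, every $w\in C^\infty(\Q_\pm)$ with
$|w|_1=O(\rho^{G_\infty\lambda+2})$ satisfies
\[
 \lambda^2\int_{\Q_\pm}|w|^2\dd\mu_\pm
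 \leq C\int_{\Q_\pm}|Z_\pm w|^2\dd\mu_\pm .
\]
\end{lemma}

\begin{proof}
We have $Z\varphi=-G'(\psi)\rho\,Yy/y\leq-c<0$ on $\Q$. The field $Z$ is
tangent to the time slices and points out of $\Q$ at $r_\pm=b$. By
\eqref{eq:size} there is no flux through $\rho=0$. Hence
\[
 0\leq\int_\Q\operatorname{div}
 \bigl(|w|^2e^{2\lambda\varphi}\rho^{-4}Z\bigr)\dd t\dd x
 \leq\int_\Q\bigl(2|w||Zw|-(2c\lambda-C)|w|^2\bigr)\dd\mu ,
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}[Transition estimate]\label{lem:transition}
For any framed maps $s_\pm$, with $C$ independent of $\lambda$,
\[
 \sum_\pm\int_{\mathcal A_\pm}|\xi|^2\dd\mu_\pm
 \leq C\sum_\pm\int_{\Q_\pm}|v_\pm|^2\dd\mu_\pm .
\]
\end{lemma}

\begin{proof}
For $a\in[b,2b]$ let $\Omega_a=\{x\in\B:r_+>a,\ r_->a\}$, a connected
smooth domain. Suppose that $\zeta\in H^1(\Omega_a)$ vanishes on the
collar and that $|\partial_x\zeta|\leq C_0|\zeta|+F$. We claim that
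\begin{equation}\label{eq:poincare}
 \|\zeta\|_{H^1(\Omega_a)}\leq C\|F\|_{L^2(\Omega_a)},
\end{equation}
with $C$ depending on $C_0$ but not on $a$. The domains are uniformly
bi-Lipschitz equivalent by maps fixing the collar, so we may fix $a$. If
the claim were false, there would be $\zeta_i,F_i$ with
$\|\zeta_i\|_{L^2}=1$ and $\|F_i\|_{L^2}\to0$. A subsequence converges
weakly in $H^1$ and strongly in $L^2$ to some $\zeta\neq0$ with
$|\partial_x\zeta|\leq C_0|\zeta|$. For $\varepsilon>0$, the function
$\log(|\zeta|^2+\varepsilon)$ has gradient at most $2C_0$ and equals
$\log\varepsilon$ on the collar. Thus $|\zeta|^2\leq C\varepsilon$ for
every $\varepsilon$, which is absurd.

By \eqref{eq:xi}, \eqref{eq:poincare} and the trace theorem, at each
time $t$,
\[
 \sum_\pm\int_{r_\pm=a}|\xi|^2
 \leq C\int_{\Omega_a}\bigl(|v_+|^2+|v_-|^2\bigr)\dd x .
\]
Both weights have the form $\varphi_\pm=\Phi(t,r_\pm)$, with the same
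function $\Phi$, increasing in its second argument. So
$\Phi(t,a)\leq\min(\varphi_+,\varphi_-)$ on $\Omega_a$. Multiply by
$e^{2\lambda\Phi(t,a)}$ and integrate in $a$ and $t$.
\end{proof}

\begin{proposition}[Estimate for the difference]\label{prop:difference}
Let $g$ be as in Proposition~\ref{prop:carleman}, and let $s_\pm$ be
framed maps into $(M',\tilde g)$. There are $\lambda_1$ and $C$,
depending only on $g_*$, the weights, $m$ and the structural bounds, with
the following property. If $\lambda\geq\lambda_1$ and \eqref{eq:contact}
holds with $p\geq G_\infty\lambda+2$, then
\begin{equation}\label{eq:difference}
 \sum_\pm\Bigl(\int_{\Q_\pm}|v_\pm|_m^2\dd\mu_\pm
 +\int_{\mathcal A_\pm}|\xi|^2\dd\mu_\pm\Bigr)
 \leq C\mathcal F,\qquad
 \mathcal F:=\sum_\pm\int_{\Q_\pm}\mathfrak e_\pm^2\dd\mu_\pm .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The basic estimate.}
By \eqref{eq:vanish} and \eqref{eq:size}, the quantities
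\[
 I_1=\sum_\pm\int_{\Q_\pm\setminus\mathcal A_\pm}[u_\pm]^2\dd\mu_\pm,
 \quad
 I_2=\sum_\pm\int_{\mathcal A_\pm}[u_\pm]^2\dd\mu_\pm,
 \quad
 I_3=\sum_\pm\int_{\Q_\pm}|v_\pm|_1^2\dd\mu_\pm
\]
are finite. Choose cutoffs $\chi_\pm(x)\in[0,1]$ that vanish near
$\{r_\pm\leq b\}$ and equal one near $\{r_\pm\geq2b\}$. Apply
\eqref{eq:carleman} to the components of $\chi_\pm u_\pm$, and use
\eqref{eq:wave}:
\[
 \lambda I_1\leq C(I_1+I_2+I_3+\mathcal F).
\]
The commutator of $Z$ and $\D$ has the form $\M\D$. So
\eqref{eq:transport} gives
$|Zv|+|Z\D v|\leq C(|v|_1+[u]+\mathfrak e)$. The factor $\rho$ in front
of $u_0$ is used here. By Lemma~\ref{lem:transport},
\[
 \lambda^2I_3\leq C(I_1+I_2+I_3+\mathcal F).
\]
On $\mathcal A_\pm$ we have $r_\mp>2b\geq r_\pm$, and hence
$\varphi_\pm\leq\varphi_\mp$. There, \eqref{eq:xi} gives
$[u_\pm]\leq[u_\mp]+C(|\xi|+|v_+|+|v_-|)$. By
Lemma~\ref{lem:transition},
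\[
 I_2\leq C(I_1+I_3).
\]
For large $\lambda$, the three inequalities imply
$I_1+I_2+I_3\leq C\mathcal F$. Lemma~\ref{lem:transition} then bounds the
terms with $\xi$ in \eqref{eq:difference}.

\smallskip
\emph{Step 2: Higher derivatives.}
We show by induction on $i=0,\dots,m$ that, on each patch,
\[
 \int_\Q\Bigl(|v|_i^2+\sum_{j\leq m-i}|u_j|_i^2\Bigr)\dd\mu
 \leq C\mathcal F .
\]
Step~1 covers $i=0$. By \eqref{eq:prolong},
$\D u_j=\M u_j+\M u_{j+1}+\M v$. So the bound at level $i<m$ gives the
bound for the $u_j$ at level $i+1$. Now apply up to $i+1$ derivatives
$\D$ to \eqref{eq:transport}, and use Lemma~\ref{lem:transport}. This
gives the bound for $v$ at level $i+1$.
\end{proof}

It remains to arrange \eqref{eq:contact} for two metrics with different
data. For this we subtract finitely many terms of the boundary expansion,
using Lemma~\ref{lem:correction}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
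\emph{Step 1: Choice of $\epsilon$, and the map $\Psi$.}
Take $\epsilon\leq\min(\epsilon_0,1)$ so small that the tensors within
$4\epsilon$ of $\bar g_*$ are uniformly Lorentzian, with $dt$ timelike.
Let $g\in\mathscr B$. Let $\tilde g$ be any admissible metric on $M_T$
with the same boundary metric as $g$ and with
$\|\rho^2(\tilde g-g)\|_3\leq3\epsilon$.

If $\tilde g=g$, the ordinary differential equation \eqref{eq:ode} has
the solution $(\id,e)$. In general, its coefficients are bounded in
$C^2$ on the relevant compact sets. They differ from those for
$\tilde g=g$ by $O(\epsilon)$ in $C^1$, and so do the initial values at
$r=r_0$. Since $T_0<T$, for small $\epsilon$ the developments $s_\pm$
exist on all of $\Q_\pm$, and $\Psi_\pm-\id=O(\epsilon)$ in $C^1$. Define
\begin{equation}\label{eq:Psi}
 \Psi=\chi_+\Psi_++(1-\chi_+)\Psi_-\qquad\text{on }\overline M_{T_0}.
\end{equation}
This map is the identity on the collar. It is $C^1$-close to the identity
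on a convex set, so it is an embedding into $\overline M_T$. We may also
assume that it maps $\{r\leq r_0\}$ into $\{r<(1+r_0)/2\}$. This fixes
$\epsilon$, independently of $\mathscr B$ and $l$.

\smallskip
\emph{Step 2: Choice of the other constants.}
Let $m=l+n+1$ and $K=1+\sup_{g\in\mathscr B}\|\bar g\|_{m'+2}$. If
$\|\rho^2\tilde g\|_{m'+2}\leq K$, the structural bounds of $s_\pm$ are
uniform, by differentiation of \eqref{eq:ode}. So $\lambda_1$ in
Proposition~\ref{prop:difference} is uniform. Fix
$\lambda\geq\max(\lambda_1,m+1)$, and then an integer
$p\geq G_\infty\lambda+2$. Lemma~\ref{lem:correction}, with this $p$ and
$j=m'+2$, provides $k$ and a constant $C_1$. Write
$\delta=\delta_k(g,g')$. If $C_1\delta>\epsilon$, then \eqref{eq:obs}
holds with $\Psi=\id$, because $\mathscr B$ is bounded. Otherwise we take
for $\tilde g=g'-\rho^{-2}h$ the metric given by that lemma. It meets all
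the conditions above.

\smallskip
\emph{Step 3: The estimate.}
Since $s_\pm$ are developments, Lemma~\ref{lem:correction} gives
$\mathfrak e_\pm\leq C\delta\rho^p$. By \eqref{eq:size},
$\mathcal F\leq C\delta^2$. Next,
\[
 \rho^2(\Psi_\pm^*\tilde g-g)
 =\rho^2g_{ac}(\tilde\theta^a\tilde\theta^c-\theta^a\theta^c)
 =\rho^{-1}\M v_\pm .
\]
The Cartesian derivatives of this tensor of order at most $m$ are bounded
by $C\rho^{-m-1}|v_\pm|_m$. As $\lambda\geq m+1$, the estimates
\eqref{eq:difference} and \eqref{eq:size} yield
\[
 \|\rho^2(\Psi_\pm^*\tilde g-g)\|_{H^m(\Q_\pm\cap M_{T_1})}\leq C\delta .
\]
By \eqref{eq:difference} and repeated differentiation of \eqref{eq:xi},
we also have $\|\xi\|_{H^{m+1}(\mathcal A_+\cap M_{T_1})}\leq C\delta$.
Thus $\Psi^*\tilde g-\Psi_+^*\tilde g$ is $O(\delta)$ in $H^m$ on
$\mathcal A_+\cap M_{T_1}$. Away from $\mathcal A_+$, the map $\Psi$
coincides with $\Psi_+$ or $\Psi_-$. Sobolev embedding gives
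\[
 \|\rho^2(\Psi^*\tilde g-g)\|_{C^l(\overline M_{T_1})}\leq C\delta .
\]
Finally, $h$ is supported in $\{r\geq(1+r_0)/2\}$, so
$\rho^2(\Psi^*g'-\Psi^*\tilde g)=h$. Since $\|h\|_l\leq C\delta$, this
proves \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
We first construct $\eta$ with $\eta''+\eta>0$ on $(-T_0,T_0)$. Choose
$a<1$ with $\max(\pi/2,T_0/\sqrt5)<\pi/(2a)<T_0$. Let $f\geq0$ be a
mollification of $\cos(at)\mathbf 1_{|t|<\pi/(2a)}$, supported in
$(-T_0,T_0)$. The two corners contribute positive Dirac masses to the
second derivative, so $f''+f\geq(1-a^2)f$. This is positive for
$|t|\leq T_0/\sqrt5$. The function $(T_0^2-t^2)^3$ has second derivative
$6(T_0^2-t^2)(5t^2-T_0^2)$, which is nonnegative on the rest of the
interval. Hence $\eta=f+\varepsilon(T_0^2-t^2)^3$ works for small
$\varepsilon>0$.

Take $y=(1-r^2)/(1+r^2)$, which equals $\rho/(1+\rho^2/4)$ on the collar.
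Then $y^2\ads=-dt^2+g_{\Sph^n}$ on a hemisphere, and $y$ is the height
function, whose Hessian is $-y\,g_{\Sph^n}$. Passing from $y^2\ads$ to
$\rho^2\ads$, we find for null $L$
\[
 B(L,L)=\frac{\eta''+\eta}{\eta}\,dt(L)^2
 +\frac{2\eta}{y}\,L\Bigl(\log\frac\rho y\Bigr)\,
 L\Bigl(\frac y\eta\Bigr).
\]
The form $y^{-1}d\log(\rho/y)$ is smooth up to the boundary. So the
identity holds there too, and $\ads$ is null convex. That null convexity
is an open condition is shown in Step~1 of the proof of
Lemma~\ref{lem:weight}. Given $T>\pi/2$ and $T_1<T$, we apply
Theorem~\ref{thm:main} with $\max(T_1,\pi/2)<T_0<T$.
\end{proof}

Part (ii) of Theorem~\ref{thm:sharp} is proved in
Section~\ref{sec:short}.

\section{Proof of the Carleman estimate}\label{sec:carleman}

In this section $\nabla$, $\Hess$, $\Box$ and
$\langle\cdot,\cdot\rangle$ refer to $\bar g$. We drop the sign $\pm$
from $\Q$, $\psi$ and $\varphi$. The two degenerations of the weight are
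measured by
\[
 \sigma=\frac1{T_0-t}+\frac1{T_0+t},\qquad \Lambda=\sigma+\frac1\rho .
\]
Since $\eta$ vanishes to third order at $\pm T_0$,
\begin{equation}\label{eq:eta}
 \Bigl|\frac{\eta'}\eta\Bigr|=3\sigma+O(1),\qquad
 \frac{\eta''}\eta=6\sigma^2+O(\sigma),\qquad
 (\log\eta)''=-3\sigma^2+O(\sigma).
\end{equation}

\subsection{Construction of the weight}

We use Finsler's lemma \cite{Finsler}: if $q_1,q_2$ are quadratic forms
on a finite-dimensional real space, and $q_1(X)>0$ whenever $q_2(X)=0$
and $X\neq0$, then $q_1-cq_2$ is positive definite for some real $c$. It
plays a similar role in \cite{MS}.

\begin{lemma}\label{lem:weight}
There are $b,\epsilon_0,\gamma,A,C>0$, a function $G$ with
$1\leq G'\leq G_\infty$, and a function $c$ on each patch, such that for
every vacuum metric with $\|\bar g-\bar g_*\|_3\leq\epsilon_0$ we have,
on $\Q\cap\{|t|<T_0\}$,
\begin{gather}
 (\Hess\varphi-c\bar g)(X,X)+A(X\varphi)^2\geq\gamma\sigma^2|X|^2
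 \quad\text{for all }X,\label{eq:W1}\\
 (\Hess\varphi+c\bar g)(\nabla\varphi,\nabla\varphi)
 \geq\gamma\Lambda^4,\label{eq:W2}\\
 |\partial^j\varphi|\leq C\Lambda^j\quad(1\leq j\leq4),\qquad
 |\partial^jc|\leq C\Lambda^{2+j}\quad(0\leq j\leq2).\label{eq:W3}
\end{gather}
\end{lemma}

\begin{proof}
We allow $A$ to increase and $\gamma$ to decrease from line to line.

\smallskip
\emph{Step 1: The gradient inequality.}
Let $\beta=y\,d\eta/\eta-dy$ and $\tau=-\bar g_*^{-1}(dt,dt)>0$. We claim
that for $g=g_*$ there is a $C^3$ function $c_0$, equal to
$-4\tau\sigma^2$ near $|t|=T_0$, such that
\begin{equation}\label{eq:Bpos}
 (B-c_0\bar g)(X,X)+A\beta(X)^2\geq\gamma\sigma^2|X|^2
 \quad\text{on }(-T_0,T_0)\times\overline\B .
\end{equation}
By \eqref{eq:eta},
\[
 B+4\tau\sigma^2\bar g_*
 =\sigma^2\bigl(2dt^2+4(dt^2+\tau\bar g_*)\bigr)+O(\sigma).
\]
The form $dt^2+\tau\bar g_*$ is nonnegative, and it is positive on
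$\ker dt$. This proves \eqref{eq:Bpos} near $|t|=T_0$. At any other
point, including the points with $r=1$, apply Finsler's lemma to $B$ and
$\bar g_*$ on $\ker\beta$. This gives a number $c_0$. A second
application, to $B-c_0\bar g_*$ and $\beta^2$, gives $A$. The resulting
inequality holds in a neighbourhood of the point. It is preserved by
convex combinations of $c_0$ and by increasing $A$. A finite partition of
unity proves the claim.

Now replace $g_*$ by a vacuum metric $g$ with
$\|\bar g-\bar g_*\|_3\leq\epsilon_0$. Both $\partial_\rho\gv$ and
$\partial_\rho\gv_*$ vanish at $\rho=0$, so $B$ changes by
$O(\epsilon_0\sigma)$. Also, $c_0\bar g$ changes by
$O(\epsilon_0\sigma^2)$. Hence \eqref{eq:Bpos} persists for small
$\epsilon_0$. In particular, $g$ is null convex. Replacing $y$ by $y_\pm$
changes $B$ and $\beta$ by $O(b)$ and $O(b\sigma)$, respectively. So
\eqref{eq:Bpos} persists again if $b$ is small. We fix such a $b$, and
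write $y$ for $y_\pm$. We have $\beta=y\,d\psi$ and
\[
 \Hess\psi=B+d\psi^2-2\frac{\eta'}\eta\,d\psi\,dt .
\]
Young's inequality absorbs the last term, and we obtain
\begin{equation}\label{eq:psi1}
 (\Hess\psi-c_0\bar g)(X,X)+A(X\psi)^2\geq\gamma\sigma^2|X|^2 .
\end{equation}

\smallskip
\emph{Step 2: The zeroth-order inequality for large $\Lambda$.}
Put
\[
 H=(\Hess\psi+c_0\bar g)(\nabla\psi,\nabla\psi),\qquad
 P=\tau\sigma^2,\qquad Q=\rho^{-2}.
\]
Since $\langle\nabla t,\nabla\rho\rangle=0$ on the collar, we have
$y^{-1}\langle\nabla t,\nabla y\rangle=O(1)$ and
$y^{-2}\langle\nabla y,\nabla y\rangle=Q+O(1)$. Using \eqref{eq:eta}, we
find
\begin{gather*}
 \Hess\psi=-3\sigma^2dt^2+y^{-2}dy^2+O(\sigma),\qquad c_0=-4P+O(1),\\
 \sigma^2\,dt(\nabla\psi)^2=9P^2+O(\epsilon_0\sigma^4+\sigma^3),\qquad
 y^{-1}dy(\nabla\psi)=-Q+O(\sigma),\\
 \langle\nabla\psi,\nabla\psi\rangle=Q-9P+O(\epsilon_0\sigma^2+\sigma).
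\end{gather*}
Up to an error $O(\epsilon_0\Lambda^4+\Lambda^3)$, the function $H$
therefore equals
\[
 -27P^2+Q^2-4P(Q-9P)=(Q-2P)^2+5P^2 .
\]
After decreasing $\epsilon_0$, we get $H\geq\gamma\Lambda^4$ wherever
$\Lambda\geq\Lambda_0$, for some fixed $\Lambda_0$.

\smallskip
\emph{Step 3: Convexification.}
The set $\Q\cap\{\Lambda\leq\Lambda_0\}$ is compact, and $d\psi\neq0$ on
it. Write $a=\langle\nabla\psi,\nabla\psi\rangle$. Taking $X=\nabla\psi$
in \eqref{eq:psi1} gives $H-2c_0a+Aa^2\geq\gamma_1>0$ on this set. So
$H+A_1a^2\geq\gamma_1/2$ there, for a fixed $A_1$. Choose
$0\leq\chi\in C_c^\infty(\mathbb R)$ equal to one on the values that
$\psi_+$ and $\psi_-$ take on these compact sets. Let $G$ solve
$G''=A_1\chi G'$, with $G'=1$ near $-\infty$, and put $c=G'(\psi)c_0$.
Then
\begin{align*}
 \Hess\varphi-c\bar g&=G'\,(\Hess\psi-c_0\bar g)+G''d\psi^2,\\
 (\Hess\varphi+c\bar g)(\nabla\varphi,\nabla\varphi)
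 &=(G')^3\bigl(H+A_1\chi(\psi)a^2\bigr).
\end{align*}
These identities give \eqref{eq:W1} and \eqref{eq:W2}. The bounds
\eqref{eq:W3} hold because $G'$ and all its derivatives are bounded.
\end{proof}

\subsection{The weighted identity}

\begin{proof}[Proof of Proposition~\ref{prop:carleman}]
Assume first that $w$ is real and compactly supported in the interior of
$\Q$. Integrals and $L^2$ norms $\|\cdot\|$ are taken with the volume form
of $\bar g$, which is comparable to $\dd t\dd x$. Set
$U=e^{\lambda\varphi}w$, $q=\Box\varphi-2c$, and
\[
 P_1=\Box U+\lambda^2\langle\nabla\varphi,\nabla\varphi\rangle U,\qquad
 P_2=-2\lambda\langle\nabla\varphi,\nabla U\rangle-\lambda qU .
\]
Then $P_1+P_2=e^{\lambda\varphi}\Box w+2\lambda cU$. Integration by parts
gives
\begin{align*}
 \int P_1P_2={}&2\lambda\int(\Hess\varphi-c\bar g)(\nabla U,\nabla U)\\
 &+2\lambda^3\int(\Hess\varphi+c\bar g)(\nabla\varphi,\nabla\varphi)U^2
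 -\frac\lambda2\int(\Box q)U^2 .
\end{align*}
By \eqref{eq:W3} and the $C^3$ bound on $\bar g$, we have
$|q|+|c|\leq C\Lambda^2$ and $|\Box q|\leq C\Lambda^4$. In particular,
\[
 \|P_2\|^2\geq2\lambda^2\|\langle\nabla\varphi,\nabla U\rangle\|^2
 -C\lambda^2\|\Lambda^2U\|^2 .
\]
Insert these facts, \eqref{eq:W1} and \eqref{eq:W2} into the inequality
$\|P_1+P_2\|^2\geq2\int P_1P_2+\|P_2\|^2$. For large $\lambda$ we get
\begin{equation}\label{eq:conjugated}
 \lambda\|\sigma\partial U\|^2
 +\lambda^2\|\langle\nabla\varphi,\nabla U\rangle\|^2
 +\lambda^3\|\Lambda^2U\|^2\leq C\|e^{\lambda\varphi}\Box w\|^2 .
\end{equation}
Since $d\rho/\rho=-d\psi+O(\sigma)$ and $N=\rho\nabla\rho$,
\[
 \rho^{-2}|NU|\leq
 C\bigl(|\langle\nabla\varphi,\nabla U\rangle|+\sigma|\partial U|\bigr).
\]
It follows that
\[
 e^{\lambda\varphi}\rho^{-2}[w]\leq
 C\bigl(|\langle\nabla\varphi,\nabla U\rangle|+\sigma|\partial U|
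 +\lambda\Lambda^2|U|\bigr).
\]
So \eqref{eq:conjugated} proves \eqref{eq:carleman} with
$\rho^2\Box_{\bar g}$ in place of $\Box_g$. By \eqref{eq:box} the
difference is a multiple of $Nw$, which is absorbed for large $\lambda$.

For general $w$, apply this result to $\zeta_Rw$. Here
$\zeta_R=\zeta(\Lambda/R)$, where $\zeta\in C_c^\infty(\mathbb R)$ equals
one on $[0,1]$. We have $|\partial^j\zeta_R|\leq C\Lambda^j$ and
$\rho\Lambda\leq C\sigma$. Hence
\[
 |\Box_g(\zeta_Rw)-\zeta_R\Box_gw|\leq
 C\sigma^2|w|_1\mathbf 1_{\Lambda\geq R}.
\]
By \eqref{eq:size} and the bound $\eta\leq C\sigma^{-3}$, the function
$e^{\lambda\varphi}\rho^{-2}\sigma^2|w|_2$ is bounded. We let
$R\to\infty$ and use dominated convergence.
\end{proof}

\appendix

\section{The boundary expansion and the lower time obstruction}
\label{app:A}

\subsection{Subtracting the boundary expansion}

By Taylor's formula in $(\rho,z)$, a regular function has a unique
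asymptotic expansion $\sum_i\rho^ip_i(\log\rho)$, where the $p_i$ are
polynomials with coefficients smooth on $\Gamma_T$. We recall the
Fefferman--Graham recursion \cite{FG,Graham}. With $D=\rho\partial_\rho$
and traces taken with respect to $\gv$, the tangential and normal
Einstein equations are
\begin{align*}
 D(D-n)\gv-(\tr D\gv)\gv
 &=D\gv\,\gv^{-1}D\gv-\tfrac12(\tr D\gv)D\gv+2\rho^2\Ric(\gv),\\
 \tr\bigl(D(D-2)\gv\bigr)&=\tfrac12\tr\bigl(D\gv\,\gv^{-1}D\gv\bigr).
\end{align*}
On the term of order $i\geq1$ in $\gv$, the operator $D$ acts as
$D_i=i+\partial_{\log\rho}$. The equations therefore express
\[
 D_i(D_i-n)\operatorname{tf}p_i,\qquad D_i(D_i-2n)\tr p_i,\qquad
 D_i(D_i-2)\tr p_i
\]
through terms of lower order. Here the trace and the trace-free part
refer to $\gv^{(0)}$. This determines $p_i$, except for the constant term
of $\operatorname{tf}p_n$. So $p_1=0$, and every coefficient is a
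universal smooth function of finitely many derivatives of
$(\gv^{(0)},\gv^{(n)})$. In particular, solutions with the same
holographic data satisfy \eqref{eq:contact} for every $p$.

\begin{lemma}\label{lem:correction}
Let $\mathscr B$ and $\epsilon$ be as in the proof of
Theorem~\ref{thm:main}, and let $p\geq1$, $j\geq3$. There are $k$ and
$C_1$ with the following property. For $g,g'\in\mathscr B$, with
$\delta=\delta_k(g,g')$, there is a regular symmetric tensor $h$,
supported in $\{r\geq(1+r_0)/2\}$, with $\|h\|_j\leq C_1\delta$. If
$C_1\delta\leq\epsilon$, then $\tilde g=g'-\rho^{-2}h$ is admissible and
\[
 \rho^2(\tilde g-g)=o(\rho^p),\qquad
 \bigl|\rho^2(\Ric(\tilde g)+n\tilde g)\bigr|_j\leq C_1\delta\rho^p .
\]
\end{lemma}

\begin{proof}
Let $h$ be the part of order at most $p$ in the expansion of $\gv'-\gv$,
multiplied by a fixed cutoff in $\rho$. By the recursion,
$\|h\|_{p+j+3}\leq C\delta$ if $k$ is large. The relation
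$\rho^2(\tilde g-g)=o(\rho^p)$ holds by construction.

The Cartesian components of $\rho^2(\Ric(g)+ng)$ are smooth functions of
$(x,\bar g,\D\bar g,\D^2\bar g)$. Regular functions are closed under
smooth composition. They are also closed under $\D$, with the loss of one
derivative, because $\rho\partial_\rho z=nz+\rho^n$ for even $n$. Let $f$
be any $\D$-derivative of order at most $j$ of
$\rho^2(\Ric(\tilde g)+n\tilde g)$. Comparison with the vacuum metric
$g'$ gives $\|f\|_{p+1}\leq C\delta$. Comparison with the vacuum metric
$g$ gives $f=o(\rho^p)$.

Expand a representative of $f$ in $(\rho,z)$ up to total degree $p$. The
remainder is at most $C\delta\rho^{p+1}$, and the coefficients are at
most $C\delta$. The coefficient of $\rho^iz^{i'}$ vanishes if
$i+ni'\leq p$, since $f=o(\rho^p)$. All other monomials are $O(\rho^p)$.
Hence $|f|\leq C\delta\rho^p$ on the collar. Outside the collar, $f=0$.
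\end{proof}

\subsection{The lower time obstruction}\label{sec:short}

Let $\gamma_0$ be the hyperbolic metric on $\B$. With
$\varrho=2r/(1-r^2)$, the Kottler metric of mass $\mathfrak m$ is
\[
 g_{\mathfrak m}=-V\,dt^2+V^{-1}d\varrho^2+\varrho^2g_{\Sph^{n-1}},
 \qquad V=1+\varrho^2-2\mathfrak m\varrho^{2-n}.
\]
We use the gluing theorem of Chru\'sciel and Delay
\cite[Theorem~1.1 and Section~5]{CD09}. Fix two concentric balls,
relatively compact in $\B$. Let $\gamma$ be a smooth metric on the larger
one, of scalar curvature $-n(n-1)$, invariant under $x\mapsto-x$, and
close enough to $\gamma_0$. Then there is a smooth metric on $\B$ with
the same scalar curvature that equals $\gamma$ on the smaller ball and
equals the slice $t=0$ of some $g_{\mathfrak m}$ outside the larger one.
It is constructed by the inverse function theorem. As
$\gamma\to\gamma_0$ smoothly, $\mathfrak m$ tends to zero and the glued
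metric tends to $\gamma_0$ in any prescribed $C^j$ norm on the larger
ball.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
In $\ads$ the function $\vartheta=2\arctan r$ changes at most at unit
rate in $t$ along causal curves, and the boundary is $\vartheta=\pi/2$.
Choose $T'>T$ and $R>0$ with $T'+R<\pi/2$.

\smallskip
\emph{Step 1: Initial data.}
Choose distinct numbers $a_1,\dots,a_n$ with sum zero. On the ball
$\{\vartheta\leq R\}$ solve
\[
 \Delta_{\gamma_0}\phi=\frac{n(n-2)}4
 \bigl(\phi^{\frac{n+2}{n-2}}-\phi\bigr),\qquad
 \phi|_{\vartheta=R}=1+\varepsilon\sum a_ix_i^2 .
\]
The linearization $\Delta_{\gamma_0}-n$ at $\phi=1$ is invertible. So for
small $\varepsilon$ there is an even solution
\[
 \phi=1+\varepsilon\phi_1(r)\sum a_ix_i^2+O(\varepsilon^2),
\]
where $\phi_1(0)\neq0$ by separation of variables. The metric
$\phi^{4/(n-2)}\gamma_0$ has scalar curvature $-n(n-1)$. Its trace-free
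Ricci tensor at the origin is a nonzero multiple of
$\varepsilon\operatorname{diag}(a_i)$, up to $O(\varepsilon^2)$. Gluing
gives a complete metric $\gamma_\varepsilon$ on $\B$ that is a Kottler
slice for $\vartheta\geq R$ and has $n$ distinct Ricci eigenvalues at the
origin.

\smallskip
\emph{Step 2: Evolution.}
With zero second fundamental form, $\gamma_\varepsilon$ solves the
constraint equations. Choose a background metric that equals
$g_{\mathfrak m}$ for $\vartheta\geq R$ and tends to $\ads$ as
$\varepsilon\to0$. Solve the Einstein equations in wave gauge relative to
it. By Cauchy stability and finite propagation speed
\cite[Chapter~7]{HE}, for small $\varepsilon$ the solution exists for
$|t|\leq T'$, equals $g_{\mathfrak m}$ in a fixed neighbourhood of the
boundary, and is as close to $\ads$ as we wish in a prescribed $C^j$
norm on the complement.

The Fefferman--Graham coordinates of $\ads$ are regular for $r>0$. Hence
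those of the solution, for the boundary metric $-dt^2+g_{\Sph^{n-1}}$,
cover a neighbourhood of the collar of $M_T$. A diffeomorphism close to
the identity thus turns the solution into a vacuum metric $g$ on $M_T$.
This metric is as close to $\ads$ as required, and it is rotation
invariant near $\Gamma_T$. The initial slice becomes a totally geodesic
hypersurface $\Sigma\subset M_{T_1}$, equal to $\{t=0\}$ near the
boundary.

\smallskip
\emph{Step 3: Two metrics with the same data.}
For each $\mathsf O\in O(n)$, the vacuum metric $\mathsf O^*g$ coincides
with $g$ near $\Gamma_T$. Suppose that no pair $(g,\mathsf O^*g)$ has the
stated property. Then every $\mathsf O$ extends from a neighbourhood of
the boundary to an isometric embedding $(M_{T_1},g)\to(M_T,g)$. This
embedding maps $\Sigma$ to itself, because $\Sigma$ is closed, connected
and totally geodesic.

Join the origin of $\Sigma$ to a large centred sphere by a shortest
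geodesic. It meets the sphere orthogonally and continues radially to
infinity. The rotations fixing this radial ray form a group $O(n-1)$.
Their extensions fix the whole geodesic. By parallel transport, they act
on the tangent space at the origin in the standard way. So the Ricci
tensor of $\gamma_\varepsilon$ has an eigenvalue of multiplicity at least
$n-1\geq2$ there. This contradicts Step~1.
\end{proof}

\section{Complete spacetimes and extension of symmetries}\label{app:B}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We use the patches and weights associated with $g_*=g$.

\smallskip
\emph{Part \textup{(i)}.}
Take $\tilde g=g'$ and $m=1$. Then \eqref{eq:contact} holds for all $p$.
Let $\mathcal U_\pm\subset\Q_\pm$ be the maximal domain of the
development $s_\pm$. It is relatively open, and it is a union of initial
arcs of integral curves of $Y_\pm$. Put
\[
 K_\pm(c)=\Q_\pm\cap\bigl(\{r\geq r_0\}\cup\{\psi_\pm\geq c\}\bigr).
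\]
Let $c_*$ be the infimum of those $c$ for which
$K_\pm(c)\subset\mathcal U_\pm$ for both signs. Then $c_*<\infty$, since
$K_\pm(c)$ lies in the collar for large $c$.

Fix $c>c_*$. Choose a cutoff $\zeta\in[0,1]$, supported in
$\mathcal U_\pm$ and equal to one near $K_\pm(c)$. Let
$\Pi:\Q_\pm\to\mathcal U_\pm$ move each point along its $Y_\pm$-curve
from the radius $r_\pm$ to the radius $\zeta r_\pm+(1-\zeta)r_0$. Then
$s_\pm\circ\Pi$ is a framed map on all of $\Q_\pm$. Its defect is bounded
and supported in $\{r\leq r_0,\ \psi_\pm\leq c\}$. For all large
$\lambda$, Proposition~\ref{prop:difference} gives
\[
 \sum_\pm\int_{\Q_\pm}|v_\pm|^2\dd\mu_\pm\leq Ce^{2\lambda G(c)} .
\]
Let $\lambda\to\infty$ and then $c\downarrow c_*$. We find
$\alpha_\pm=0$ on $\{\psi_\pm>c_*\}$. On this set $\Psi_\pm$ is a local
isometry and $f_a=d\Psi_\pm(e_a)$.

Suppose that $c_*$ is finite. Let $q\in\Q_\pm\cap\{r\leq r_0\}$ satisfy
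$\psi_\pm(q)=c_*$, and take a nearby earlier point $q'$ on its
$Y_\pm$-curve. The short geodesics from $q'$ to the points of the arc
$(q',q]$ have directions close to $Y_\pm$. So they are spacelike, and
$\psi_\pm$ and $r_\pm$ decrease along them. Those ending before $q$
therefore stay in the region where $\Psi_\pm$ is a local isometry. Hence
\[
 \Psi_\pm=\exp^{g'}\circ\,d\Psi_\pm(q')\circ(\exp^g_{q'})^{-1}
 \quad\text{near the arc }[q',q).
\]
By spacelike completeness, the right side is smooth near $q$. So $s_\pm$
has a limit at $q$ along the arc, and $q\in\mathcal U_\pm$. Thus
$K_\pm(c_*)\subset\mathcal U_\pm$. By compactness the same holds for some
$c<c_*$, a contradiction.

It follows that $\alpha_\pm=0$ for $|t|<T_0$. By \eqref{eq:xi} and
\eqref{eq:poincare}, $s_+=s_-$ on the overlap. The two maps $\Psi_\pm$
join to give the required local isometry.

\smallskip
\emph{Part \textup{(ii)}.}
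Extend $X$ to the collar independently of $\rho$, and then to
$\overline M_T$ by a radial cutoff. Its flow $\Phi_\tau$ preserves
$\rho$. Fix $T'\in(T_0,T)$. For small $\tau$, the metric $\Phi_\tau^*g$
is a vacuum metric on $M_{T'}$. It is close to $g$ and has the same
holographic data. Apply the proof of Theorem~\ref{thm:main} to this pair.
Here $h=0$, and the map $\Psi_\tau$ in \eqref{eq:Psi} satisfies
$\Psi_\tau^*\Phi_\tau^*g=g$ for $|t|<T_0$. It is built from solutions of
\eqref{eq:P} and \eqref{eq:ode}, so it depends smoothly on $\tau$, and
$\Psi_0=\id$. The derivative of $\Phi_\tau\circ\Psi_\tau$ at $\tau=0$ is
a Killing field that equals $X$ on the collar.
\end{proof}

\end{document}
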